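\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Inverses of contractions and interpolation]{Inverses of Hilbert-space contractions and Carleson's interpolation theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the best constant in Carleson's interpolation theorem, for sequences with separation constant $\delta$, is exactly $\min_{p>1}\frac{p+1}{p-1}\,\delta^{-p}$. The same number controls the negative powers of every Hilbert-space contraction $T$ spanned by eigenvectors with such eigenvalues, and it is the sharp constant for the inverses $\phi(T)^{-1}$. We also show that Carleson's theorem does not extend to general uniform algebras: it fails in the unit ball of $c_0$, and the constant in the polydisk grows at least like a power of the dimension. This answers a question going back to Berndtsson, Chang and Lin.
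\end{abstract}

\keywords{Contraction, compressed shift, interpolating sequence, uniform algebra, polydisk, lattice gas}

\subjclass[2020]{Primary 30E05, 46J15; Secondary 32A35, 47A30, 47A45}

\maketitle

\section{Introduction}\label{S:intro}

All Hilbert spaces below are complex, and a \emph{contraction} is a linear operator of norm at most one. We write $\DD$ and $\TT$ for the open unit disk and the unit circle, and $H^\infty(\Omega)$ for the algebra of bounded holomorphic functions on a domain $\Omega$.

How large are the negative powers of a contraction with a given spectrum? For spectra of measure zero in $\TT$, this problem was studied by Ransford \cite{Ra24} in connection with a conjecture of Esterle, which has since been proved by Ransford \cite{Ra26} and by Verreault \cite{Ve26}. The method of \cite{Ra24} is to pass to a compressed shift $S_\theta$, and to estimate $\|\phi(S_\theta)^{-1}\|$ by solving an interpolation problem in $H^\infty(\DD)$. The inner functions $\theta$ that arise there are singular. In this article we take up the opposite case, where $\theta$ is a Blaschke product and the contraction is spanned by its eigenvectors. The interpolation problem is then that of Carleson.

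Let $A$ be a uniform algebra. The \emph{pseudo-hyperbolic distance} between two characters $x,y$ of $A$ is
\[
\rho(x,y):=\sup\{|f(x)|: f\in A,\ \|f\|\le1,\ f(y)=0\}.
\]
Given a finite or infinite sequence $Z=(x_j)$ of distinct characters, set
\[
\delta_j:=\prod_{i\ne j}\rho(x_i,x_j)
\quad\text{and}\quad
\delta(Z):=\inf_j\delta_j .
\]
The \emph{interpolation constant} $M(Z)$ is the infimum of those $M$ such that, whenever $\sup_j|w_j|\le1$, there exists $f\in A$ with $\|f\|\le M$ and $f(x_j)=w_j$ for all $j$. We call $Z$ \emph{interpolating} if $M(Z)<\infty$. When $Z$ lies in a domain $\Omega$, it is understood that $A=H^\infty(\Omega)$. The basic result of the subject is due to Carleson.

\begin{theorem}[\cite{Ca58}]\label{T:Carleson}
A sequence $Z\subset\DD$ is interpolating if and only if $\delta(Z)>0$.
\end{theorem}

We shall settle two questions about this theorem. The first is to find the best constant in it, namely
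\[
M_\delta:=\sup\{M(Z): Z\subset\DD,\ \delta(Z)\ge\delta\}\qquad(0<\delta<1).
\]
The classical estimates are
\[
M_\delta\le\Bigl(\frac{1+\sqrt{1-\delta^2}}{\delta}\Bigr)^2
\quad\text{and}\quad
M_\delta\le\frac{2e}{\delta}\log\frac{e}{\delta^2}.
\]
The first is due to Earl \cite{Ea70}, and the second comes from the interpolation formula of Jones \cite{Jo83}. The order of magnitude of the second is known to be correct. For a close study of the constants that Jones's formula yields, see Nicolau, Ortega-Cerd\`a and Seip \cite{NOS04}. As far as we know, $M_\delta$ has not been determined for any value of $\delta$. Our first result determines it for all of them.

\begin{theorem}\label{T:exact}
Let $0<\delta<1$ and $L:=\log(1/\delta)$. Then
\[
M_\delta=\min_{p>1}\ \frac{p+1}{p-1}\,\delta^{-p}
=\Bigl(1+L+\sqrt{L^2+2L}\Bigr)\exp\sqrt{L^2+2L}.
\]
In particular, $M_\delta\sim 2e\,\delta^{-1}\log(1/\delta)$ as $\delta\to0$.
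\end{theorem}

Here is the operator form of this result. There is no restriction on the rank of $I-T^*T$.

\begin{theorem}\label{T:operator}
Let $Z=(z_j)\subset\DD$ satisfy $\delta(Z)\ge\delta$, and let $T$ be a contraction on a Hilbert space $H$ such that the spaces $\ker(T-z_jI)$ span a dense subspace of $H$. Then $T=XNX^{-1}$, where $N$ is normal and $\|X\|\|X^{-1}\|\le M_\delta$. If $\phi$ is a polynomial with $\inf_j|\phi(z_j)|>0$, then
\begin{equation}\label{E:inverse}
\|\phi(T)^{-1}\|\le\frac{M_\delta}{\inf_j|\phi(z_j)|}.
\end{equation}
In particular, if $r:=\min_j|z_j|>0$, then $\|T^{-n}\|\le M_\delta\, r^{-n}$ for all $n\ge1$. The constant in \eqref{E:inverse} is sharp, even for matrices with $\rank(I-T^*T)=1$.
\end{theorem}

The second question is how far the sufficiency in Theorem~\ref{T:Carleson} depends on the disk. The next result is due to Berndtsson for the ball, and to Berndtsson, Chang and Lin for the polydisk.

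\begin{theorem}[\cite{Be85,BCL87}]
Let $Z$ be a sequence in the Euclidean unit ball of $\CC^d$ or in the polydisk $\DD^d$. If $\delta(Z)>0$, then $Z$ is interpolating.
\end{theorem}

In the ball, the bound obtained for $M(Z)$ is independent of $d$. In the polydisk it is not. This leads to the following question, which goes back to \cite{BCL87}.

\begin{question}\label{Q:BCL}
Can $M(Z)$ be bounded in terms of $\delta(Z)$ alone, for finite sets $Z$ of characters of an arbitrary uniform algebra? For algebras such as $H^\infty(\Omega)$, is every sequence $Z\subset\Omega$ with $\delta(Z)>0$ interpolating?
\end{question}

Galindo, Lindstr\"om and Miralles \cite{GLM09} showed that a positive answer for the unit ball of $c_0$ would imply a positive answer for all dual uniform algebras. Our second main result shows that the answer is no.

\begin{theorem}\label{T:counter}
\leavevmode
\begin{enumerate}[\normalfont(i)]
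\item There is a constant $c>0$ such that, for each $d\ge2$, some finite set $Z\subset\DD^d$ satisfies
\[
\delta(Z)\ge e^{-2}\quad\text{and}\quad M(Z)\ge c\,d^{1/8}/\sqrt{\log d}.
\]
\item There is a non-interpolating sequence $Z=(x_j)$ in the open unit ball of $c_0$ such that $\delta(Z)>0$ and, for every $\alpha>1/2$,
\[
\lim_{j\to\infty}\ \sum_{i\ne j}\bigl(1-\rho(x_i,x_j)\bigr)^\alpha=0.
\]
\end{enumerate}
\end{theorem}

The condition $\delta(Z)>0$ corresponds to the exponent $\alpha=1$. Thus the sequence in (ii) is far sparser than this condition requires, and in particular $\delta_j\to1$. The exponent $1/2$ is the exact threshold, because of the following complement. It is proved by a standard Hilbert-space argument, for which we claim no novelty.

\begin{proposition}\label{P:half}
Let $Z=(x_j)$ be a finite set of characters of a uniform algebra, or a sequence in a domain of a Banach space. If $\delta(Z)>0$, then
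\[
M(Z)\le\frac{1}{\delta(Z)}\Bigl(1+\sup_j\sum_{i\ne j}\sqrt{1-\rho(x_i,x_j)^2}\Bigr).
\]
\end{proposition}

The upper bounds in Theorems~\ref{T:exact} and \ref{T:operator} come from viewing the characteristic polynomial of a Gram matrix as the partition function of a lattice gas. This is done in \S\ref{S:gram}, and the outcome is applied to contractions in \S\ref{S:contractions}. The matching examples are constructed in \S\ref{S:sharp}, using Green potentials. In \S\ref{S:polydisk} we prove an inequality for bounded holomorphic functions of many variables, from which we deduce Theorem~\ref{T:counter} in \S\ref{S:return}. Some remaining problems are listed in \S\ref{S:conclusion}.


\section{Gram matrices}\label{S:gram}

\subsection{A partition function}

Let $V$ be a finite set, and let $w_{ij}=w_{ji}\in[0,1]$ for distinct $i,j\in V$. For $\Lambda\subset V$ and $c=(c_j)_{j\in V}$, define
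\[
\Xi_\Lambda(c):=\sum_{S\subset\Lambda}\ \prod_{j\in S}(-c_j)\prod_{\{i,j\}\subset S}w_{ij},
\]
the last product being over the two-element subsets of $S$. In statistical mechanics, this is the partition function of a repulsive lattice gas. The following lemma and its proof are due to Dobrushin \cite{Do96} when $w_{ij}\in\{0,1\}$, and to Sokal \cite{So01} in general. It is closely related to the Lov\'asz local lemma, as is explained in \cite{SS05}.

\begin{lemma}\label{L:gas}
Let $\mu>0$, and suppose that
\begin{equation}\label{E:gas}
0\le c_i\le\frac{\mu}{1+\mu}\prod_{j\ne i}\frac{1}{1+\mu(1-w_{ij})}\quad(i\in V).
\end{equation}
Then $\Xi_V(c)>0$.
\end{lemma}

\begin{proof}
We have $\Xi_\emptyset=1$. We show by induction on $|\Lambda|$ that, for all $c$ satisfying \eqref{E:gas},
\begin{equation}\label{E:induction}
0<\Xi_{\Lambda\setminus\{i\}}(c)\le(1+\mu)\,\Xi_\Lambda(c)\quad(i\in\Lambda).
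\end{equation}
Let $i\in\Lambda$ and $\Lambda':=\Lambda\setminus\{i\}$. By the induction hypothesis, $\Xi_{\Lambda'}(c)>0$. Separating the sets $S$ that contain $i$ from those that do not, we obtain
\[
\Xi_\Lambda(c)=\Xi_{\Lambda'}(c)-c_i\,\Xi_{\Lambda'}(c'),
\]
where $c'$ is obtained from $c$ by replacing $c_j$ with $w_{ij}c_j$ for each $j\in\Lambda'$.

Make these replacements one at a time, noting that each of them preserves \eqref{E:gas}. The function $\Xi_{\Lambda'}$ is affine in $c_j$, and equals $\Xi_{\Lambda'\setminus\{j\}}$ when $c_j=0$. Hence the $j$-th replacement changes $\Xi_{\Lambda'}$ into
\[
w_{ij}\,\Xi_{\Lambda'}+(1-w_{ij})\,\Xi_{\Lambda'\setminus\{j\}},
\]
which, by the induction hypothesis, is at most $(1+\mu(1-w_{ij}))\,\Xi_{\Lambda'}$. Together with \eqref{E:gas}, this gives $c_i\Xi_{\Lambda'}(c')\le\frac{\mu}{1+\mu}\Xi_{\Lambda'}(c)$, and \eqref{E:induction} follows.
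\end{proof}

\subsection{Reproducing kernels}

Let $z_1,\dots,z_n$ be distinct points of $\DD$, and set
\[
k_j(z):=\frac{\sqrt{1-|z_j|^2}}{1-\overline{z}_jz},\qquad
b_j(z):=\frac{z-z_j}{1-\overline{z}_jz},\qquad
\rho_{ij}:=\rho(z_i,z_j)=|b_i(z_j)|.
\]
The $k_j$ are the normalized reproducing kernels of the Hardy space $H^2$. Their use in interpolation goes back to Shapiro and Shields \cite{SS61}.

\begin{theorem}\label{T:riesz}
Let $p>1$ and $\kappa:=(p-1)/(p+1)$. For all $a_1,\dots,a_n\in\CC$,
\begin{equation}\label{E:riesz}
\kappa\sum_j\delta_j^{1+p}|a_j|^2\le\Bigl\|\sum_ja_jk_j\Bigr\|_2^2\le\frac1\kappa\sum_j\delta_j^{1-p}|a_j|^2.
\end{equation}
\end{theorem}

\begin{proof}
Let $V:=\{1,\dots,n\}$ and $S\subset V$. The orthogonal complement of $\{k_i:i\in S\}$ in $H^2$ is $(\prod_{i\in S}b_i)H^2$. So, for $j\notin S$, the distance from $k_j$ to the span of these kernels is $\prod_{i\in S}\rho_{ij}$. By induction we obtain Cauchy's determinant formula
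\[
\det\bigl(\langle k_j,k_i\rangle\bigr)_{i,j\in S}=\prod_{\{i,j\}\subset S}\rho_{ij}^2 .
\]
Set $w_{ij}:=\rho_{ij}^2$ and $c_j:=\kappa\delta_j^{p-1}$, and let $G$ be the Gram matrix of the vectors $\sqrt{c_j}\,k_j$. Expanding in principal minors, we find that
\[
\det(I-tG)=\Xi_V(tc)\quad(0\le t\le1).
\]
Let $\mu:=(p-1)/2$. Then $\kappa=\mu/(1+\mu)$, and
\[
1+\mu(1-w_{ij})\le e^{\mu(1-w_{ij})}\le w_{ij}^{-\mu}=\rho_{ij}^{1-p}.
\]
Thus $tc$ satisfies \eqref{E:gas}, and Lemma~\ref{L:gas} shows that $\det(I-tG)>0$ for all $t\in[0,1]$. As $G$ is positive, it follows that $\|G\|<1$. This proves the right-hand inequality in \eqref{E:riesz}, as well as its dual form
\begin{equation}\label{E:dual}
\sum_jc_j|\langle g,k_j\rangle|^2\le\|g\|_2^2\quad(g\in L^2(\TT)).
\end{equation}

For the left-hand inequality we use the usual conjugation on a model space. Let $f:=\sum_ja_jk_j$ and $B:=\prod_jb_j$, and put $g:=B\overline{zf}$ on $\TT$. Since $(B/b_j)k_j=B\overline{zk_j}$ on $\TT$, and since $B/b_j$ vanishes at $z_i$ for $i\ne j$, we have
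\[
|\langle g,k_j\rangle|=|\langle f,(B/b_j)k_j\rangle|=\delta_j|a_j|.
\]
As $\|g\|_2=\|f\|_2$, the result follows from \eqref{E:dual}.
\end{proof}


\section{Contractions spanned by eigenvectors}\label{S:contractions}

Until Theorem~\ref{T:exact} has been proved, we write
\[
m(\delta):=\min_{p>1}\ \frac{p+1}{p-1}\,\delta^{-p}\quad(0<\delta<1).
\]
With $L=\log(1/\delta)$, the minimum is attained when $p^2=1+2/L$. For this $p$ we have $pL=\sqrt{L^2+2L}$ and $(p+1)/(p-1)=1+L+pL$. This gives the closed formula in Theorem~\ref{T:exact}, and shows that $m$ is continuous.

\begin{theorem}\label{T:similar}
Under the hypotheses of Theorem~\ref{T:operator}, let $H_j:=\ker(T-z_jI)$, and let $N:=\bigoplus_jz_jI$, acting on the orthogonal direct sum $\bigoplus_jH_j$. Then $T=XNX^{-1}$, where $\|X\|\|X^{-1}\|\le m(\delta)$.
\end{theorem}

\begin{proof}
Let $u_j\in H_j$ for $1\le j\le n$, and set
\[
v_j:=(1-|z_j|^2)^{-1/2}(I-T^*T)^{1/2}u_j.
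\]
Since $\langle(I-T^*T)u_i,u_j\rangle=(1-z_i\overline{z}_j)\langle u_i,u_j\rangle$, we have
$\langle u_i,u_j\rangle=\langle v_i,v_j\rangle\langle k_j,k_i\rangle$.
In particular $\|v_j\|=\|u_j\|$. If $(e_l)$ is an orthonormal basis of the span of the $v_j$, then
\[
\Bigl\|\sum_ju_j\Bigr\|^2=\sum_l\Bigl\|\sum_j\langle e_l,v_j\rangle k_j\Bigr\|_2^2.
\]
Apply \eqref{E:riesz} to each term, with the optimal value of $p$. Both of its inequalities remain true if the $\delta_j$ are decreased, so we may use the numbers $\delta_j$ belonging to the whole sequence $Z$. As $\kappa\delta_j^p\ge1/m(\delta)$, we obtain
\[
\frac{1}{m(\delta)}\sum_j\delta_j\|u_j\|^2\le\Bigl\|\sum_ju_j\Bigr\|^2\le m(\delta)\sum_j\delta_j\|u_j\|^2.
\]
Hence the map $(u_j)\mapsto\sum_j\delta_j^{-1/2}u_j$, which has dense range, extends to an isomorphism $X:\bigoplus_jH_j\to H$ with $\|X\|,\|X^{-1}\|\le m(\delta)^{1/2}$. Clearly $TX=XN$.
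\end{proof}

To return to interpolation, we use the compressed shift. Let $Z\subset\DD$ be a finite set, and let $B$ be the Blaschke product with simple zeros at its points. Denote by $S_B$ the compression of multiplication by $z$ to $H^2\ominus BH^2$.

\begin{theorem}\label{T:sarason}
The contraction $S_B$ acts on a space of dimension $|Z|$, its set of eigenvalues is $Z$, and $\rank(I-S_B^*S_B)=1$. For every polynomial $\phi$,
\[
\|\phi(S_B)\|=\inf\{\|f\|_\infty: f\in H^\infty(\DD),\ f=\phi\text{ on }Z\}.
\]
\end{theorem}

\begin{proof}
The formula is due to Sarason \cite{Sa67}. All these facts are collected in \cite[\S2]{Ra24}.
\end{proof}

A norm on $\CC^n$ attains its maximum over $\overline{\DD}{}^n$ at a point of $\TT^n$, and $\TT^n$ is invariant under taking reciprocals. Therefore
\begin{equation}\label{E:MZ}
M(Z)=\max\bigl\{\|\phi(S_B)^{-1}\|:\phi\text{ a polynomial},\ |\phi|=1\text{ on }Z\bigr\}.
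\end{equation}

\begin{corollary}\label{C:upper}
We have $M_\delta\le m(\delta)$.
\end{corollary}

\begin{proof}
For finite sets $Z$, combine \eqref{E:MZ} with Theorem~\ref{T:similar}. For infinite sequences, apply this to finite subsets and use Montel's theorem.
\end{proof}


\section{Nearly extremal sequences}\label{S:sharp}

In this section we prove that $M_\delta\ge m(\delta)$. The examples are pairs of finite Blaschke products, the zeros of one being obtained by displacing those of the other. Such displacements were used by Earl \cite{Ea70} to prove his upper bound.

\subsection{Green potentials}

By conformal invariance we may work in the upper half-plane $\HH$, whose Green function is
\[
g(z,w):=-\log\rho(z,w)=\frac12\log\Bigl(1+\frac{4\im z\im w}{|z-w|^2}\Bigr).
\]
Finite subsets of $\HH$ are now counted with multiplicity. For such a set $Z$, let $U_Z(z):=\sum_{w\in Z}g(z,w)$. For $z\in Z$, let $U_Z^*(z)$ be the same sum with one occurrence of $z$ omitted. Thus $U_Z^*\le L$ on $Z$ if and only if the points of $Z$ are distinct and $\delta(Z)\ge e^{-L}$. The harmonic measure of a compact set $F\subset\RR$ is
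\[
\omega_F(z):=\frac1\pi\int_F\frac{\im z}{|z-x|^2}\,dx.
\]

\begin{lemma}\label{L:rouche}
Let $Z,W\subset\HH$ be finite, the points of $Z$ being distinct. If $|W|<|Z|$ and $U_W\ge a$ on $Z$, then $M(Z)\ge e^a$.
\end{lemma}

\begin{proof}
Transfer to $\DD$, and let $b$ be the Blaschke product with zeros $W$. Then $|b|\le e^{-a}$ on $Z$. If $M(Z)<e^a$, then some $f$ with $\|f\|_\infty<1$ agrees with $b$ on $Z$. By Rouch\'e's theorem, $b-f$ has only $|W|$ zeros in $\DD$, which is a contradiction.
\end{proof}

Fix $L,a>0$ and a compact set $F\subset\RR$. Consider sequences $(Z_N,W_N)_{N\ge1}$ of pairs of finite, possibly empty, subsets of $\HH$. We say that such a sequence \emph{tends to $F$ with limit $(h_1,h_2)$} if:
\begin{itemize}
\item $|Z_N|=|W_N|$ for all $N$;
\item every neighbourhood of $F$ contains $Z_N\cup W_N$ for all large $N$;
\item $U_{Z_N}\to h_1$ and $U_{W_N}\to h_2$ locally uniformly on $\HH$.
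\end{itemize}
We call the sequence \emph{good} if, uniformly on $Z_N$ as $N\to\infty$,
\[
U^*_{Z_N}\le L+o(1)\quad\text{and}\quad U_{W_N}\ge a-o(1).
\]
Let $\cP(F)$ be the set of limits of good sequences tending to $F$. It contains $(0,0)$, and a diagonal argument shows that it is closed under locally uniform convergence.

\begin{lemma}\label{L:superpose}
Let $(h_1,h_2)\in\cP(F)$, and let $(Z_N,W_N)$ tend to $F$ with limit $(h_1',h_2')$. Suppose that, uniformly on $Z_N$,
\[
U^*_{Z_N}+h_1\le L+o(1)\quad\text{and}\quad U_{W_N}+h_2\ge a-o(1).
\]
Then $(h_1+h_1',h_2+h_2')\in\cP(F)$.
\end{lemma}

\begin{proof}
Let $(Z_K',W_K')$ be a good sequence tending to $F$ with limit $(h_1,h_2)$. Fix $N$ and let $K\to\infty$. On the finite set $Z_N$ we have $U_{Z_K'}\to h_1$ and $U_{W_K'}\to h_2$. Also $U_{Z_N}\to0$ uniformly on $Z_K'$, because $U_{Z_N}$ vanishes continuously on $\RR$. Choose $K=K(N)\ge N$ so that all three errors are less than $1/N$. Then $(Z_N\cup Z'_{K(N)},\,W_N\cup W'_{K(N)})$ is a good sequence with the required limit.
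\end{proof}

Let $I:=[0,1]$, and define
\[
\cS:=\{(u,v)\in[0,\infty)^2:(u\omega_I,v\omega_I)\in\cP(I)\}.
\]
This is a closed set containing $(0,0)$. Since $g$ is invariant under real translations and positive dilations, any other compact interval gives the same set $\cS$.

\begin{lemma}\label{L:moves}
Let $(u,v)\in\cS$.
\begin{enumerate}[\normalfont(i)]
\item If $0<t<1$, then $(tu,tv)\in\cS$.
\item If $\eta>0$ and $p>1$ satisfy
\[
u+\log\frac{\sinh\eta}{\eta}\le L\quad\text{and}\quad v+\log\frac{p+1}{p-1}\ge a,
\]
then $(u+\eta,\,v+p\eta)\in\cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We claim that $(u\omega_F,v\omega_F)\in\cP(I)$ whenever $F$ is a finite union of disjoint compact subintervals of $I$. Suppose that this holds for $F$, and let $J\subset I\setminus F$ be a further interval. Take a good sequence $(Z_N,W_N)$ tending to $J$ with limit $(u\omega_J,v\omega_J)$. Since $\omega_F\to0$ uniformly on $Z_N$, Lemma~\ref{L:superpose} gives the claim for $F\cup J$. The claim follows by induction.

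Now take $F_N:=\bigcup_{k=0}^{N-1}[k/N,(k+t)/N]$. Then $\omega_{F_N}\to t\omega_I$ locally uniformly, so $(tu,tv)\in\cS$.

(ii) Let $J$ be a compact interval in $(0,1)$. Put $y_N:=\eta/(2\pi N)$ and, with $k$ running through the integers, set
\[
Z_N:=\Bigl\{\frac kN+iy_N:\frac kN\in J\Bigr\},\qquad
W_N:=\Bigl\{\frac kN+ipy_N:\frac kN\in J\Bigr\}.
\]
We have $g(z,x+iy)=2y\im z/|z-x|^2+O(y^2)$ as $y\to0$, uniformly for $x\in J$ and for $z$ in a compact subset of $\HH$. Forming Riemann sums, we see that $(Z_N,W_N)$ tends to $I$ with limit $(\eta\omega_J,p\eta\omega_J)$. On $Z_N$ we have
\[
U_{Z_N}^*\le\sum_{k\ge1}\log\Bigl(1+\frac{\eta^2}{\pi^2k^2}\Bigr)=\log\frac{\sinh\eta}{\eta}
\]
and
\[
U_{W_N}\ge g(i,ip)=\log\frac{p+1}{p-1}.
\]
Moreover $\omega_I\to1$ uniformly on $Z_N$. By Lemma~\ref{L:superpose},
\[
(u\omega_I+\eta\omega_J,\ v\omega_I+p\eta\omega_J)\in\cP(I).
\]
It remains to let $J$ increase to $(0,1)$.
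\end{proof}

\subsection{Proofs of Theorems~\ref{T:exact} and \ref{T:operator}}

\begin{proof}[Proof of Theorem~\ref{T:exact}]
By Corollary~\ref{C:upper}, it is enough to show that $M_\delta\ge e^a$ whenever $0<a<\log m(\delta)$. As $m$ is continuous, we can choose $0<\ell<L<\log(1/\delta)$ with $a<\log m(e^{-\ell})$. Thus
\begin{equation}\label{E:nofixed}
a<p\ell+\log\frac{p+1}{p-1}\quad(p>1).
\end{equation}
Form the set $\cS$ using these values of $L$ and $a$, and let
\[
v^*:=\sup\{v:(\ell,v)\in\cS\}.
\]
The set on the right is non-empty, as we see by applying Lemma~\ref{L:moves}(ii) to $(0,0)$, with $\eta=\ell$ and with $p$ close to $1$.

We claim that $v^*\ge a$. If not, then $(\ell,v^*)\in\cS$ because $\cS$ is closed, and we can define $p>1$ by
\[
v^*+\log\frac{p+1}{p-1}=a.
\]
From \eqref{E:nofixed} we get $v^*<p\ell$. Applying Lemma~\ref{L:moves}(ii) with $\eta$ small, and then Lemma~\ref{L:moves}(i) with $t=\ell/(\ell+\eta)$, we obtain
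\[
\Bigl(\ell,\ \frac{\ell v^*+p\ell\eta}{\ell+\eta}\Bigr)\in\cS.
\]
The second coordinate exceeds $v^*$. This contradiction proves the claim.

Now let $0<\epsilon<\log(1/\delta)-L$. By the claim, there exist $(\ell,v)\in\cS$ and $z_0\in\HH$ with $v\omega_I(z_0)>a-\epsilon$. Let $(Z_N,W_N)$ be a good sequence tending to $I$ with limit $(\ell\omega_I,v\omega_I)$, and put $Z:=Z_N\cup\{z_0\}$ and $W:=W_N$. Note that $g(\cdot,z_0)\to0$ uniformly on $Z_N$. Hence, for $N$ large, we have $U_Z^*\le L+\epsilon$ and $U_W\ge a-\epsilon$ on the whole of $Z$. So $\delta(Z)\ge\delta$, while $M(Z)\ge e^{a-\epsilon}$ by Lemma~\ref{L:rouche}. Letting $\epsilon\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:operator}]
Since $m(\delta)=M_\delta$, the estimates follow from Theorem~\ref{T:similar}. The sets $Z$ just constructed are finite, so the sharpness follows from Theorem~\ref{T:sarason} and \eqref{E:MZ}.
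\end{proof}


\section{Bounded holomorphic functions of many variables}\label{S:polydisk}

We now turn to Question~\ref{Q:BCL}. This section is independent of the preceding ones, and its aim is the following result.

\begin{theorem}\label{T:key}
Let $m\ge1$ and $n\ge2$ be integers. There is a set $Z$ of $n$ points in $\DD^{n(n+1)/2}$ such that
\[
\rho(x,y)\ge\frac{4^m-1}{4^m+1}\quad(x,y\in Z,\ x\ne y)
\qquad\text{and}\qquad
M(Z)\ge\frac1{17}\Bigl(\frac{n}{m2^m}\Bigr)^{1/2}.
\]
\end{theorem}

Each pair of points of $Z$ will be given a coordinate of its own, which keeps them far apart. We shall see that, nonetheless, every bounded holomorphic function takes nearly the same value at most points of $Z$.

\subsection{Two elementary lemmas}

We replace $\DD$ by the right half-plane $\Pi$, in which $\rho(\lambda,\lambda')=|\lambda-\lambda'|/|\lambda+\overline{\lambda'}|$.

\begin{lemma}\label{L:atom}
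Let $0<a<1<t<b$ and
\[
0<\tau\le\frac{(1-a)(b-t)}{(t-a)(b-1)}.
\]
Then there is a probability measure $\nu$ on the closed disk with diameter $[a,b]$ such that $\nu(\{t\})=\tau$ and $\int f\,d\nu=f(1)$ for all $f$ holomorphic on $\Pi$.
\end{lemma}

\begin{proof}
Let $\sigma_1,\sigma_t$ be the harmonic measures of this disk at $1$ and $t$. The map $\lambda\mapsto(\lambda-a)/(b-\lambda)$ takes the open disk onto $\Pi$, and takes $1,t$ to positive numbers $\xi<\xi'$ with $\xi/\xi'\ge\tau$. The Poisson kernels of $\Pi$ satisfy
\[
\frac{\xi}{\xi^2+y^2}\ge\frac{\xi}{\xi'}\cdot\frac{\xi'}{\xi'^2+y^2}\quad(y\in\RR),
\]
so $\sigma_1\ge\tau\sigma_t$. Let $\nu$ be the sum of $\sigma_1-\tau\sigma_t$ and a mass $\tau$ at the point $t$.
\end{proof}

\begin{lemma}\label{L:bessel}
Let $(A_i)$ be independent events, each of probability $\tau\in(0,1)$, and let $F$ be a random variable with $|F|\le1$. Then
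\[
\sum_i\bigl|\EE(F\mid A_i)-\EE F\bigr|^2\le1/\tau.
\]
\end{lemma}

\begin{proof}
The variables $e_i:=(1_{A_i}-\tau)/\sqrt{\tau(1-\tau)}$ are orthonormal, and $\EE(F\mid A_i)-\EE F=\sqrt{(1-\tau)/\tau}\ \EE(Fe_i)$. Now use Bessel's inequality.
\end{proof}

\subsection{The configuration}

Given a finite set $V$, let $\Omega_V$ be the set of all pairs $(s,h)$, where $s=(s_j)_{j\in V}$ and $h=(h_{jk})_{j,k\in V,\,j\ne k}$ have entries in $\Pi$, and
\[
h_{kj}=1/h_{jk}.
\]
Since $\lambda\mapsto1/\lambda$ is an automorphism of $\Pi$, the manifold $\Omega_V$ is biholomorphic to a polydisk of dimension $|V|(|V|+1)/2$. Whenever we specify $h_{jk}$, it is understood that $h_{kj}$ is its reciprocal.

Let $o\in\Omega_V$ be the point all of whose entries are $1$. For $R>1$, $E\ge1$ and $i\in V$, let $x_i(R,E)\in\Omega_V$ be the point given by
\[
s_i=R,\qquad h_{ik}=E,\qquad s_k=1,\qquad h_{jk}=1\qquad(j,k\ne i).
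\]
Define $\beta(R,E)\in[0,\infty]$ to be the supremum of
\[
\Bigl(\sum_{i\in V}\bigl|f(x_i(R,E))-f(o)\bigr|^2\Bigr)^{1/2},
\]
taken over all finite sets $V$ and all $f$ in the closed unit ball of $H^\infty(\Omega_V)$.

Given $\lambda=(\lambda_j)\in\Pi^V$, we write $X(\lambda)$ for the point of $\Omega_V$ with $s_j=\lambda_j$ and $h_{jk}=1$ for all $j,k$.

\begin{lemma}\label{L:base}
For $R>1$, we have $\beta(R,1)\le\sqrt R$.
\end{lemma}

\begin{proof}
Take $\nu$ as in Lemma~\ref{L:atom} with $t=R$, and let $\lambda_j$ $(j\in V)$ be independent with law $\nu$. Let $\|f\|_\infty\le1$ and $F:=f(X(\lambda))$. Integrating one variable at a time, we get $\EE F=f(o)$ and $\EE(F\mid\lambda_i=R)=f(x_i(R,1))$. By Lemma~\ref{L:bessel}, $\beta(R,1)^2\le1/\tau$. As $a\to0$ and $b\to\infty$, we may let $\tau\to1/R$.
\end{proof}

The next lemma is the heart of the matter. It shows that doubling $E$ multiplies $\beta^2$ by little more than $2$, although it divides $1-\rho(E,1/E)$ by about $4$.

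\begin{lemma}\label{L:step}
Let $\gamma\ge2$, $E\ge2$ and $\tau:=\frac12(1-1/\gamma)^2$. Then
\[
\beta(2\gamma E,E)\le\tau^{-1/2}\bigl(\beta(\gamma E,E/2)+1\bigr).
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{L:atom} with $a=1/\gamma$, $t=2$ and $b=\gamma E^2$. This is legitimate, since $(1-a)/(2-a)\ge\frac12(1-1/\gamma)$ and $(b-2)/(b-1)\ge1-1/\gamma$. The closed disk with diameter $[a,b]$ is precisely $\{\lambda:\rho(\lambda,E)\le\rho(\gamma E,1)\}$. Let $\lambda_j$ $(j\in V)$ be independent variables in this disk with law $\nu$. As $\lambda\mapsto E/\lambda$ is an automorphism of $\Pi$, we have
\begin{equation}\label{E:pick}
\rho(E/\lambda_j,1)\le\rho(\gamma E,1)\quad(j\in V).
\end{equation}
The events $A_i:=\{\lambda_i=2\}$ are independent, with probability $\tau$. Set
\[
S=S(\lambda):=\{i\in V:\lambda_i=2\}.
\]

Fix $f\in H^\infty(\Omega_V)$ with $\|f\|_\infty\le1$, and write $x_i:=x_i(2\gamma E,E)$. For $i\in V$, let $Y_i(\lambda)\in\Omega_V$ be the point given by
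\[
s_i=2\gamma E,\qquad h_{ik}=E/\lambda_k,\qquad s_k=\lambda_k,\qquad h_{jk}=1\qquad(j,k\ne i).
\]
It does not depend on $\lambda_i$, it is holomorphic in the remaining variables, and it equals $x_i$ when they are all $1$. Therefore
\begin{equation}\label{E:means}
f(x_i)=\EE\bigl(f(Y_i)\mid A_i\bigr),\qquad\text{and likewise}\qquad f(o)=\EE f(X).
\end{equation}

We claim that, for each fixed $\lambda$,
\begin{equation}\label{E:claim}
\sum_{i\in S}\bigl|f(Y_i(\lambda))-f(X(\lambda))\bigr|^2\le\beta(\gamma E,E/2)^2 .
\end{equation}
We may suppose that $S\ne\emptyset$. By \eqref{E:pick} and the two-point case of Pick's theorem, for each $k\in V\setminus S$ there is a holomorphic map $\psi_k:\Pi\to\Pi$ with
\[
\psi_k(1)=1\quad\text{and}\quad\psi_k(\gamma E)=E/\lambda_k.
\]
Define a holomorphic map $\Psi:\Omega_S\to\Omega_V$, $(s',h')\mapsto(s,h)$, by
\[
s_j:=\begin{cases}2s_j',&j\in S,\\ \lambda_j,&j\notin S,\end{cases}
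\qquad
h_{jk}:=\begin{cases}h'_{jk},&j,k\in S,\\ \psi_k(s_j'),&j\in S,\ k\notin S,\\ 1,&j,k\notin S.\end{cases}
\]
Clearly $\Psi$ sends the point $o$ of $\Omega_S$ to $X(\lambda)$. Let $i\in S$, and consider the image of the point $x_i(\gamma E,E/2)$ of $\Omega_S$. It has $s_i=2\gamma E$, and $s_k=\lambda_k$ for $k\ne i$. For $k\in S\setminus\{i\}$ it has $h_{ik}=E/2=E/\lambda_k$, and for $k\notin S$ it has $h_{ik}=\psi_k(\gamma E)=E/\lambda_k$. Its entries $h_{jk}$ with $j,k\ne i$ are all equal to $1$. So this image is $Y_i(\lambda)$. Applying the definition of $\beta(\gamma E,E/2)$ to $f\circ\Psi$, we obtain \eqref{E:claim}.

By the Cauchy--Schwarz inequality and \eqref{E:claim},
\[
\sum_{i\in V}\bigl|\EE\bigl(f(Y_i)-f(X)\mid A_i\bigr)\bigr|^2
\le\frac1\tau\,\EE\sum_{i\in S}|f(Y_i)-f(X)|^2\le\frac{\beta(\gamma E,E/2)^2}{\tau}.
\]
Also, by Lemma~\ref{L:bessel},
\[
\sum_{i\in V}\bigl|\EE\bigl(f(X)\mid A_i\bigr)-\EE f(X)\bigr|^2\le\frac1\tau .
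\]
In view of \eqref{E:means}, the lemma follows from the triangle inequality in $\ell^2(V)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:key}]
Let $\gamma:=m+1$, let $\tau$ be as in Lemma~\ref{L:step}, and put $\beta_k:=\beta(\gamma2^{k+1},2^k)$. Lemmas~\ref{L:base} and \ref{L:step} give
\[
\beta_0\le\sqrt{2\gamma}\le2\sqrt m\quad\text{and}\quad\beta_k\le\tau^{-1/2}(\beta_{k-1}+1)\quad(k\ge1).
\]
Now $\tau\le1/2$, and $\tau^{-m/2}=2^{m/2}(1+1/m)^m\le e2^{m/2}$. Hence
\[
\beta_m\le\tau^{-m/2}\Bigl(\beta_0+\sum_{k\ge0}\tau^{k/2}\Bigr)\le e2^{m/2}(2\sqrt m+4)\le17\sqrt{m2^m}.
\]

Take $V:=\{1,\dots,n\}$, and let $Z$ consist of the points $x_j:=x_j(\gamma2^{m+1},2^m)$. If $j\ne k$, then the coordinate $h_{jk}:\Omega_V\to\Pi$ takes the values $2^m$ at $x_j$ and $2^{-m}$ at $x_k$. Thus
\[
\rho(x_j,x_k)\ge\rho(2^m,2^{-m})=\frac{4^m-1}{4^m+1}.
\]
Let $w_1,\dots,w_n$ be the $n$-th roots of unity, and suppose that $f\in H^\infty(\Omega_V)$ satisfies $f(x_j)=w_j$ for all $j$. Since $\sum_jw_j=0$, we have
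\[
n\le\sum_j|w_j-f(o)|^2\le\beta_m^2\|f\|_\infty^2 .
\]
So $M(Z)\ge\sqrt n/\beta_m$, as required.
\end{proof}


\section{Return to Question~\ref{Q:BCL}}\label{S:return}

\subsection{The counterexamples}

\begin{proof}[Proof of Theorem~\ref{T:counter}]
(i) Since $M(Z)\ge1$ always, we may suppose that $d\ge16$. Choose $m$ with $16^m\le d<16^{m+1}$, and apply Theorem~\ref{T:key} with $n:=4^m$. As $n(n+1)/2\le d$, we can regard $Z$ as a subset of $\DD^d$ by appending zero coordinates. This changes neither $\delta(Z)$ nor $M(Z)$. Then
\[
\delta(Z)\ge\Bigl(\frac{n-1}{n+1}\Bigr)^{n-1}\ge e^{-2}
\quad\text{and}\quad
M(Z)\ge\frac{2^{m/2}}{17\sqrt m}\ge\frac{c\,d^{1/8}}{\sqrt{\log d}}.
\]

(ii) For each $m\ge1$, let $Z_m$ be the set given by Theorem~\ref{T:key} with $n=n_m:=m^22^m$. Thus $M(Z_m)\ge\sqrt m/17$. Choose $r_1<r_2<\cdots$ in $(0,1)$ recursively so that
\[
n_m\bigl(1-\rho(r_l,r_m)\bigr)^{1/2}\le4^{-m}\quad(l<m).
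\]
Let $Z$ consist of all the points $(r_m,x,0,0,\dots)$ with $m\ge1$ and $x\in Z_m$. These lie in the open unit ball of $c_0$. Restricting functions to the polydisks $\{(r_m,z,0,0,\dots)\}$, we see that $M(Z)\ge M(Z_m)$ for every $m$. Hence $Z$ is not interpolating.

Let $\alpha>1/2$, and let $y\in Z$ have first coordinate $r_m$. Coordinate projections do not increase $\rho$, so
\begin{align*}
\sum_{x\in Z\setminus\{y\}}\bigl(1-\rho(x,y)\bigr)^\alpha
&\le n_m(2\cdot4^{-m})^\alpha+\sum_{l\ne m}n_l\bigl(1-\rho(r_l,r_m)\bigr)^{1/2}\\
&\le2^\alpha m^22^{(1-2\alpha)m}+m4^{-m}.
\end{align*}
This tends to zero as $m\to\infty$. Lastly, all distances between points of $Z$ are at least $1/2$, so the case $\alpha=1$ of this estimate shows that $\delta(Z)>0$.
\end{proof}

\subsection{Quotients of uniform algebras}

For general uniform algebras, the role of the compressed shift is played by the following theorem of Cole.

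\begin{theorem}\label{T:cole}
The quotient of a uniform algebra by a closed ideal is isometrically isomorphic to an algebra of operators on a Hilbert space.
\end{theorem}

\begin{proof}
See for example \cite[\S2.3]{BL04}.
\end{proof}

Let $Z=\{x_1,\dots,x_n\}$ be a set of characters of a uniform algebra $A$. Applying Theorem~\ref{T:cole} to the ideal of functions vanishing on $Z$, we obtain a contractive homomorphism
\begin{equation}\label{E:pi}
\pi(f)=\sum_jf(x_j)P_j\quad(f\in A),
\end{equation}
where the $P_j$ are Hilbert-space idempotents with $P_iP_j=0$ for $i\ne j$, and where $M(Z)=\max_{|w_j|=1}\|\sum_jw_jP_j\|$. Restricting to the range of the orthogonal projection $\pi(1)$, we may suppose that $\sum_jP_j=I$.

\begin{proof}[Proof of Proposition~\ref{P:half}]
Closed balls of $H^\infty(\Omega)$ are compact for pointwise convergence, so it is enough to treat finite sets $Z$. Let $\pi$ be as in \eqref{E:pi}, and let $s$ denote the supremum in the statement. By multiplying together functions that separate $x_j$ from each of the other points, we see that $\|P_j\|\le1/\delta(Z)$.

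Let $u,v$ be unit vectors in the ranges of $P_i,P_j$ respectively, where $i\ne j$. If $\|f\|\le1$ and $f(x_j)=0$, then
\[
|f(x_i)|^2=\bigl\|\pi(f)(u-\langle u,v\rangle v)\bigr\|^2\le1-|\langle u,v\rangle|^2.
\]
Hence the orthogonal projections $Q_j$ onto the ranges of the $P_j$ satisfy $\|Q_iQ_j\|\le\sqrt{1-\rho(x_i,x_j)^2}$. The operator $\sum_jQ_j$ has the same norm as the operator matrix $(Q_iQ_j)$, so Schur's test gives $\|\sum_jQ_j\|\le1+s$. The same reasoning, with $\pi(f)^*$ in place of $\pi(f)$, applies to the orthogonal projections $Q_j'$ onto the ranges of the $P_j^*$. Since $P_j=Q_jP_jQ_j'$, for all unit vectors $u,v$ and unimodular $w_j$ we have
\[
\Bigl|\sum_jw_j\langle P_ju,v\rangle\Bigr|\le\frac1{\delta(Z)}\sum_j\|Q_j'u\|\|Q_jv\|\le\frac{1+s}{\delta(Z)}.\qedhere
\]
\end{proof}

The same representation shows that Theorem~\ref{T:operator} has no dimension-free analogue for commuting contractions, even when von Neumann's inequality holds.

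\begin{corollary}
Let $d\ge2$, and let $Z\subset\DD^d$ be as in Theorem~\ref{T:counter}\,{\normalfont(i)}. There is a commuting $d$-tuple $T$ of Hilbert-space contractions, spanned by joint eigenvectors with eigenvalues in $Z$, such that $\|q(T)\|\le\sup_{\DD^d}|q|$ for all polynomials $q$, and yet
\[
\|\phi(T)^{-1}\|\ge c\,d^{1/8}/\sqrt{\log d}
\]
for some polynomial $\phi$ with $|\phi|=1$ on $Z$.
\end{corollary}

\begin{proof}
Let $T$ consist of the images under $\pi$ of the coordinate functions. Choose unimodular numbers $w_j$ with $\|\sum_jw_jP_j\|=M(Z)$, and let $\phi(x_j)=1/w_j$.
\end{proof}


\section{Conclusion}\label{S:conclusion}

Theorem~\ref{T:operator} gives the exact constant for general inverses $\phi(T)^{-1}$, but we do not claim that it is exact for the negative powers alone. As $\delta\to0$, the loss is at most a factor $e+o(1)$. To see this, let $T$ be the cyclic shift on $\CC^N$ with weights $1,\dots,1,a$, where $0<a<1$. Its eigenvalues are the $N$-th roots of $a$, so $r=a^{1/N}$, while $\|T^{-1}\|=1/a$. As $N\to\infty$, their separation constant tends to $\delta=2a\log(1/a)/(1-a^2)$, and $1/a\sim2\delta^{-1}\log(1/\delta)$ as $a\to0$. It would be of interest to know the exact constant for negative powers.

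Theorem~\ref{T:counter} and Proposition~\ref{P:half} identify $1/2$ as the critical exponent for interpolation in uniform algebras, but they leave a gap of one logarithm. Indeed, if $n$ points satisfy $1-\rho\le\epsilon$ pairwise, then $M(Z)$ stays bounded when $n\sqrt\epsilon$ does, whereas Theorem~\ref{T:key} makes $M(Z)$ large only when $n\sqrt\epsilon/\log(1/\epsilon)$ is large. We do not know whether this logarithm is needed, nor what the correct power of $d$ is in Theorem~\ref{T:counter}(i).


\end{document}
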